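\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\zero}{\hat{0}}
\newcommand{\one}{\hat{1}}

\title{On points, lines and planes of geometric lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Geometric lattice, matroid, Whitney numbers of the second kind, points-lines-planes conjecture, log-concavity, incidence algebra}

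\begin{document}

\begin{abstract}
Mason conjectured in 1972 that the numbers $W_1$, $W_2$ and $W_3$ of points, lines and planes of a geometric lattice satisfy
\[
W_2^2\ \geq\ \frac32\cdot\frac{W_1-1}{W_1-2}\cdot W_1W_3 .
\]
We prove this statement, known as the points-lines-planes conjecture, for all finite geometric lattices, and we determine when equality holds.

We also prove a $q$-analog for lattices whose lines have at least $q+1$ points. It is an equality for projective geometries.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
Inequalities between the numbers of flats spanned by a finite set of points are among the oldest subjects of matroid theory, see the survey \cite{Aigner}. The \emph{Whitney numbers of the second kind} of a finite geometric lattice $L$ with rank function $\rho$ are
\[
W_k=|\{x\in L:\rho(x)=k\}| .
\]
The elements of ranks $1$, $2$ and $3$ are called \emph{points}, \emph{lines} and \emph{planes}.

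Much of the work on these numbers concerns the shape of the sequence $W_0,W_1,\ldots$. De Bruijn and Erd\H{o}s \cite{dBE} proved that $W_1\leq W_2$ when the rank is at least three. This is a first case of the top-heavy conjecture of Dowling and Wilson, which is now a theorem \cite{HW,BHMPW}. Rota \cite{Rota} conjectured that the sequence is unimodal. Mason \cite{Mason} conjectured that it is log-concave and, in the strongest form, that
\begin{equation}\label{mason}
W_k^2\ \geq\ \frac{k+1}{k}\cdot\frac{n-k+1}{n-k}\cdot W_{k-1}W_{k+1},\qquad 0<k<\rho(L),
\end{equation}
where $n=W_1$. Both conjectures were refuted in 2026. Larson \cite{Larson} found a matroid for which log-concavity fails at a large index, and counterexamples to unimodality followed \cite{DLW,DLLW}.

For $k=1$, the inequality \eqref{mason} says only that $W_2\leq\binom n2$. The first nontrivial case is the \emph{points-lines-planes conjecture}, which the counterexamples leave open.

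\begin{conjecture}[\cite{Mason}, see also \cite{Seymour}]\label{plp}
If $L$ is a geometric lattice of rank at least three with $n$ points, then
\[
W_2^2\ \geq\ \frac32\cdot\frac{n-1}{n-2}\cdot W_1W_3 .
\]
\end{conjecture}

Stonesifer \cite{Stonesifer} proved $W_2^2\geq W_1W_3$ for graphic matroids. Seymour \cite{Seymour} proved this inequality, and stronger forms of it, for all matroids with at most four points on each line. For point sets in real three-dimensional space, Purdy \cite{Purdy} obtained $W_2^2\geq c\,W_1W_3$ with an absolute constant $c>0$. To our knowledge, even $W_2^2\geq W_1W_3$ was not known in general. In this paper we prove Conjecture~\ref{plp} with no assumption on line sizes or representability.

One step of our proof resembles an idea from the work of Br\"and\'en and Saud Maia Leite on chain polynomials \cite[Section 3]{BS}. They multiply a counting function by the M\"obius function, read the result as a sum over elements with a prescribed join, and use semimodularity to decide which terms can occur. Their conclusions require the lattice to be triangular, so that the local counts depend on ranks only. Proposition \ref{joins} is an analogous statement for a quadratic function. In place of triangularity we use real weights on the cover relations, possibly negative, that make all points look alike.

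\begin{itemize}[leftmargin=4mm]
\item Section \ref{balanced} introduces balanced weightings, and uses them to write $W_2^2/W_1$ as a sum of contributions from lines and planes. Every geometric lattice of rank at least two has such a weighting.
\item Section \ref{rankthree} proves that each plane contributes at least $3/2$, by means of an explicit sum of squares.
\item Section \ref{main} deduces Conjecture \ref{plp}, its equality case and a sharp $q$-analog. It follows that \eqref{mason} holds for all $k$ when the rank is at most four.
\item Section \ref{higher} states what remains open for $k\geq3$.
\end{itemize}

\section{Preliminaries}
\subsection{Geometric lattices}
All lattices are finite, and our terminology is that of \cite[Chapter 3]{Stanley}. We write $x\lessdot z$ if $z$ covers $x$, and $L_k$ for the set of elements of rank $k$ in a graded lattice $L$. Thus $W_k=|L_k|$. The lattice $L$ is \emph{semimodular} if
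\[
\rho(x\vee y)+\rho(x\wedge y)\leq\rho(x)+\rho(y)\qquad\text{for all }x,y\in L,
\]
and \emph{geometric} if, in addition, each element is a join of points. Intervals of geometric lattices are geometric.

We identify an element $x$ of a geometric lattice with the set of points below it. In particular $|x|$ is the number of these points. Each line has at least two points, and two distinct points lie on exactly one line. Hence, if there are $n$ points, then
\begin{equation}\label{pairs}
\sum_{\ell\ni a}(|\ell|-1)=n-1\ \text{ for each point }a,\qquad\text{and}\qquad\sum_{\ell}|\ell|(|\ell|-1)=n(n-1).
\end{equation}
Here and below, $\ell$ ranges over lines and $a,a'$ range over points.

The only nontrivial result that we use without proof is the following.

\begin{theorem}[De Bruijn--Erd\H{o}s \cite{dBE}]\label{dbe}
A geometric lattice of rank three has at least as many lines as points.
\end{theorem}

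\subsection{The incidence algebra}
Let $I(L)$ be the algebra of real functions on the pairs $x\leq y$ in $L$, with product $(fg)(x,y)=\sum_{x\leq z\leq y}f(x,z)g(z,y)$. The constant function $\zeta=1$ is invertible, and its inverse is the M\"obius function $\mu$.

Working with polynomial coefficients, Br\"and\'en and Saud Maia Leite \cite[Proposition 3.5]{BS} showed that if $f(x,y)=\sum_{z\leq y}t^{\rho(z)}$, then
\[
(f\mu)(x,y)=\sum_{z\vee x=y}t^{\rho(z)} .
\]
They also showed that in a semimodular lattice no term of degree less than $\rho(y)-\rho(x)$ occurs. Proposition \ref{joins} below is a quadratic version of this result, and its proof follows theirs.

\section{Balanced weightings of semimodular lattices}\label{balanced}
In this section we express the quotient $W_k^2/W_{k-1}$ as a sum over the elements of ranks $k$ and $k+1$. Let $L$ be a semimodular lattice, and let $1\leq k<\rho(L)$.

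\begin{definition}
A \emph{$k$-weighting} of $L$ is an element $u\in I(L)$ such that
\begin{enumerate}[label=(\roman*)]
\item $u(x,z)=0$ unless $x\in L_{k-1}$ and $z\in L_k$, and
\item $\sum_{x\lessdot z}u(x,z)=1$ for each $z\in L_k$.
\end{enumerate}
It is \emph{balanced} if the \emph{load} $\sum_{z\gtrdot x}u(x,z)$ is the same for all $x\in L_{k-1}$.
\end{definition}

The values of $u$ are not required to be nonnegative.

\begin{example}
Suppose $L$ is triangular in the sense of \cite[Definition 3.1]{BS}, for instance a perfect matroid design. Then all elements of $L_k$ cover the same number $m$ of elements, and all elements of $L_{k-1}$ have the same number of upper covers. Assigning $1/m$ to each cover relation between these two ranks gives a balanced $k$-weighting.
\end{example}

For a $k$-weighting $u$, define $f_u,R_u\in I(L)$ by
\[
f_u(x,y)=\Bigl(\sum_{x\leq z\leq y}u(x,z)\Bigr)^2\qquad\text{and}\qquad R_u=f_u\mu .
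\]

\begin{proposition}\label{joins}
Let $x\in L_{k-1}$ and $x\leq y$. Then
\begin{equation}\label{Ru}
R_u(x,y)=\sum_{z\vee z'=y}u(x,z)\,u(x,z'),
\end{equation}
where the sum is over ordered pairs $(z,z')$ of elements covering $x$. Moreover
\begin{enumerate}[label=(\roman*)]
\item $R_u(x,y)=u(x,y)^2$ if $\rho(y)=k$, and
\item $R_u(x,y)=0$ unless $\rho(y)\in\{k,k+1\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $S\in I(L)$ be given by the right-hand side of \eqref{Ru}. Expand the square that defines $f_u(x,y)$, and sort the pairs $(z,z')$ by their join, which lies in $[x,y]$. This gives $f_u=S\zeta$, so that $S=f_u\mu=R_u$.

If $z=z'$, then the join has rank $k$. If $z\neq z'$, then $z\wedge z'=x$, and semimodularity gives $k<\rho(z\vee z')\leq 2k-(k-1)=k+1$. This proves (i) and (ii).
\end{proof}

The \emph{contribution} of an element $y\in L_{k+1}$ is
\[
Q_u(y)=\sum_{x\in L_{k-1},\ x\leq y}R_u(x,y).
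\]
Since $f_u=R_u\zeta$, Proposition \ref{joins} shows that
\begin{equation}\label{Qlocal}
Q_u(y)=\sum_{x\in L_{k-1},\ x\leq y}\Biggl(\Bigl(\sum_{x\lessdot z\lessdot y}u(x,z)\Bigr)^2-\sum_{x\lessdot z\lessdot y}u(x,z)^2\Biggr).
\end{equation}
In particular, $Q_u(y)$ depends only on the restriction of $u$ to $[\zero,y]$.

\begin{theorem}\label{resolve}
If $u$ is a balanced $k$-weighting of a semimodular lattice $L$, then
\[
\frac{W_k^2}{W_{k-1}}=\sum_{z\in L_k}\sum_{x\lessdot z}u(x,z)^2+\sum_{y\in L_{k+1}}Q_u(y).
\]
\end{theorem}

\begin{proof}
The loads add up to $W_k$, so each of them equals $W_k/W_{k-1}$. By Proposition~\ref{joins}, for each $x\in L_{k-1}$,
\[
\frac{W_k^2}{W_{k-1}^2}=f_u(x,\one)=\sum_{y\geq x}R_u(x,y)=\sum_{z\gtrdot x}u(x,z)^2+\sum_{y\in L_{k+1},\ y\geq x}R_u(x,y).
\]
Now sum over $x\in L_{k-1}$.
\end{proof}

Splitting a global quadratic form into local ones in this way is reminiscent of Garland's method \cite{Garland}.

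From now on $L$ is geometric and $k=2$. For a function $\varphi\colon L_1\to\RR$ and a line $\ell$, let
\[
m_\ell=\frac1{|\ell|}\sum_{a\in\ell}\varphi(a)
\]
be the mean of $\varphi$ on $\ell$, and define
\begin{equation}\label{uphi}
u_\varphi(a,\ell)=\frac1{|\ell|}+\varphi(a)-m_\ell,\qquad a\in\ell .
\end{equation}
Extended by zero, $u_\varphi$ is a $2$-weighting. It does not change if a constant is added to $\varphi$.

\begin{lemma}\label{exists}
If $L$ is a geometric lattice of rank at least two, then $u_\varphi$ is balanced for some $\varphi\colon L_1\to\RR$.
\end{lemma}

\begin{proof}
The load of a point $a$ is $s(a)+(\Delta\varphi)(a)$, where
\[
s(a)=\sum_{\ell\ni a}\frac1{|\ell|}\qquad\text{and}\qquad(\Delta\varphi)(a)=\sum_{a'\neq a}\frac{\varphi(a)-\varphi(a')}{|a\vee a'|}.
\]
The linear operator $\Delta$ is symmetric, and
\[
\sum_a\varphi(a)(\Delta\varphi)(a)=\sum_{\{a,a'\}}\frac{(\varphi(a)-\varphi(a'))^2}{|a\vee a'|}.
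\]
Hence its kernel consists of the constant functions, and its image consists of all functions with sum zero. Since $\sum_as(a)=W_2$, the equation $\Delta\varphi=W_2/W_1-s$ has a solution.
\end{proof}

\begin{remark}
Negative weights cannot be avoided. Take a projective plane of order $q\geq3$, and replace one of its lines by the $\binom{q+1}2$ two-point lines on the same points. Then $W_1=q^2+q+1$ and $W_2=\frac32(q^2+q)$, so $W_2/W_1<3/2$. In a nonnegative weighting, the new lines alone put a load of at least $q/2\geq3/2$ on one of their $q+1$ points.
\end{remark}

\section{Geometric lattices of rank three}\label{rankthree}
In this section we bound the contribution of a plane from below. The function $\varphi$ of Lemma \ref{exists} depends on the whole lattice, and we have no control over its restriction to a given plane. The bound must therefore hold for every $\varphi$.

Throughout the section, $P$ is a geometric lattice of rank three with $v$ points and $b$ lines. Let
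\begin{equation}\label{kappa}
\kappa(P)=\frac{b^2}{v-1}-\sum_{\ell}\frac1{|\ell|-1}.
\end{equation}

\begin{theorem}\label{local}
For every real function $\varphi$ on the points of $P$,
\[
Q_{u_\varphi}(\one)\geq\kappa(P).
\]
\end{theorem}

We prepare the proof with two lemmas. Write $u=u_\varphi$, and let
\[
U(a)=\sum_{\ell\ni a}u(a,\ell),\qquad w_\ell=|\ell|(|\ell|-1),\qquad D=\sum_\ell\sum_{a\in\ell}(\varphi(a)-m_\ell)^2 .
\]

\begin{lemma}\label{loads}
We have
\begin{enumerate}[label=(\roman*)]
\item $\sum_aU(a)=b$,
\item $\sum_aU(a)\varphi(a)=\sum_\ell m_\ell+D$, and
\item $Q_u(\one)=\sum_aU(a)^2-\sum_\ell 1/|\ell|-D$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a line $\ell$, and let $D_\ell=\sum_{a\in\ell}(\varphi(a)-m_\ell)^2$. Since $\sum_{a\in\ell}(\varphi(a)-m_\ell)=0$, the definition \eqref{uphi} gives
\[
\sum_{a\in\ell}u(a,\ell)=1,\qquad\sum_{a\in\ell}u(a,\ell)\varphi(a)=m_\ell+D_\ell,\qquad\sum_{a\in\ell}u(a,\ell)^2=\frac1{|\ell|}+D_\ell .
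\]
Sum these identities over $\ell$. For (iii), use also \eqref{Qlocal}.
\end{proof}

The second part of the next lemma is a form of the identity behind Bose's proof of Fisher's inequality \cite{Bose}.

\begin{lemma}\label{fisher}
If $\sum_a\varphi(a)=0$, then
\begin{enumerate}[label=(\roman*)]
\item $\sum_\ell w_\ell m_\ell=0$, and
\item $D=\sum_a\varphi(a)^2+\sum_\ell w_\ell m_\ell^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{pairs},
\[
\sum_\ell w_\ell m_\ell=\sum_a\varphi(a)\sum_{\ell\ni a}(|\ell|-1)=(v-1)\sum_a\varphi(a)=0 .
\]
Each ordered pair of distinct points lies on exactly one line, and therefore
\begin{align*}
\sum_\ell|\ell|^2m_\ell^2=\sum_\ell\Bigl(\sum_{a\in\ell}\varphi(a)\Bigr)^2
&=\sum_\ell\sum_{a\in\ell}\varphi(a)^2+\sum_{a\neq a'}\varphi(a)\varphi(a')\\
&=\Bigl(D+\sum_\ell|\ell|m_\ell^2\Bigr)-\sum_a\varphi(a)^2 .
\end{align*}
Rearranging gives (ii).
\end{proof}

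\begin{proof}[Proof of Theorem \ref{local}]
After adding a constant to $\varphi$, we may assume that $\sum_a\varphi(a)=0$. Consider the nonnegative numbers
\[
A=\sum_a\Bigl(U(a)-\frac bv-\varphi(a)\Bigr)^2\qquad\text{and}\qquad B=\sum_\ell w_\ell\Bigl(m_\ell+\frac1{w_\ell}-\frac b{v(v-1)}\Bigr)^2 .
\]
By Lemma \ref{loads}(i) and (ii),
\[
A=\sum_aU(a)^2-\frac{b^2}v-2\sum_\ell m_\ell-2D+\sum_a\varphi(a)^2 .
\]
By Lemma \ref{fisher}(i) and the identity $\sum_\ell w_\ell=v(v-1)$ from \eqref{pairs},
\[
B=\sum_\ell w_\ell m_\ell^2+2\sum_\ell m_\ell+\sum_\ell\frac1{w_\ell}-\frac{b^2}{v(v-1)} .
\]
Add the two expressions, and apply Lemma \ref{fisher}(ii) followed by Lemma \ref{loads}(iii):
\begin{align*}
A+B&=\sum_aU(a)^2-D+\sum_\ell\frac1{w_\ell}-\frac{b^2}{v-1}\\
&=Q_u(\one)+\sum_\ell\Bigl(\frac1{|\ell|}+\frac1{w_\ell}\Bigr)-\frac{b^2}{v-1}.
\end{align*}
Since $1/|\ell|+1/w_\ell=1/(|\ell|-1)$, this says that $Q_u(\one)=\kappa(P)+A+B$.
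\end{proof}

It remains to estimate $\kappa(P)$. For a positive integer $q$, let
\[
c_q=\frac{q(q^2+q+1)}{q+1},
\]
so that $c_1=3/2$.

\begin{proposition}\label{kappabound}
\hfill
\begin{enumerate}[label=(\roman*)]
\item If $v=3$, then $\kappa(P)=3/2$. If $v\geq4$, then $\kappa(P)\geq11/6$.
\item Let $q$ be a positive integer such that all lines of $P$ have at least $q+1$ points. Then $v\geq q^2+q+1$ and $\kappa(P)\geq c_q$. If $\kappa(P)=c_q$, then $v=q^2+q+1$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Theorem \ref{dbe} we have $b\geq v$. To prove (i), rewrite \eqref{kappa} as
\begin{equation}\label{kappa2}
\kappa(P)=\frac{b(b-v+1)}{v-1}+\sum_\ell\frac{|\ell|-2}{|\ell|-1}.
\end{equation}
Call a line \emph{long} if it has at least three points. A long line adds at least $1/2$ to the sum in \eqref{kappa2}, and any other line adds $0$. If $v=3$, then $b=3$ and no line is long, so $\kappa(P)=3/2$.

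Let $v\geq4$. If $b>v$, then the first term of \eqref{kappa2} exceeds $2$. Suppose $b=v$, so that the first term is $v/(v-1)>1$. Since $\binom v2>v$, there is a long line. If there are two long lines, then $\kappa(P)>2$. Otherwise there is exactly one, say with $j$ points, where $3\leq j\leq v-1$. The $j(v-j)$ pairs with exactly one point on this line are then distinct two-point lines. Hence $v=b\geq1+j(v-j)$, that is, $(j-1)(v-j-1)\leq0$. It follows that $v=j+1$, and
\[
\kappa(P)=\frac{j+1}j+\frac{j-2}{j-1}=2-\frac1{j(j-1)}\geq\frac{11}6 .
\]

For (ii), let $\ell$ be a line and choose a point outside $\ell$. The lines joining this point to the points of $\ell$ are distinct, and each has at least $q$ further points. Thus
\begin{equation}\label{vlower}
v\geq1+q|\ell|\geq q^2+q+1 .
\end{equation}
For $q=1$ the remaining claims follow from (i), so let $q\geq2$. Then
\[
\kappa(P)\geq b\Bigl(\frac b{v-1}-\frac1q\Bigr)\geq g(v),\qquad\text{where }\ g(t)=t\Bigl(\frac t{t-1}-\frac1q\Bigr).
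\]
For $t\geq3$ we have $g'(t)=1-1/q-1/(t-1)^2>0$. Since $g(q^2+q+1)=c_q$, the claims follow from \eqref{vlower}.
\end{proof}

\section{The points-lines-planes inequality}\label{main}
In this section we combine the two previous sections and prove Conjecture \ref{plp}. For a plane $y$ of a geometric lattice, write $\kappa(y)=\kappa([\zero,y])$.

\begin{theorem}\label{master}
If $L$ is a geometric lattice of rank at least three, then
\[
\frac{W_2^2}{W_1}\ \geq\ \sum_{\ell\in L_2}\frac1{|\ell|}+\sum_{y\in L_3}\kappa(y).
\]
\end{theorem}

\begin{proof}
By Lemma \ref{exists} there is a function $\varphi$ for which $u=u_\varphi$ is balanced. We apply Theorem \ref{resolve} with $k=2$. For each line $\ell$, the $|\ell|$ numbers $u(a,\ell)$ add up to one, so the sum of their squares is at least $1/|\ell|$.

Let $y$ be a plane. A line of $[\zero,y]$ has the same points in $[\zero,y]$ as in $L$. Hence the restriction of $u$ to $[\zero,y]$ is the weighting \eqref{uphi} defined by the restriction of $\varphi$ to the points of $y$. Theorem \ref{local} now gives $Q_u(y)\geq\kappa(y)$.
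\end{proof}

\begin{theorem}\label{qplp}
Let $L$ be a geometric lattice of rank at least three with $n$ points, and let $q$ be a positive integer such that every line of $L$ has at least $q+1$ points. Then
\[
W_2^2\ \geq\ \frac{q(q^2+q+1)}{q+1}\cdot\frac{n-1}{n-q-1}\cdot W_1W_3 .
\]
Equality holds if and only if every plane of $L$ has exactly $q^2+q+1$ points.
\end{theorem}

\begin{proof}
Note that $n>q+1$ by \eqref{vlower}. The Cauchy--Schwarz inequality and \eqref{pairs} give
\[
W_2^2\leq\Bigl(\sum_\ell|\ell|(|\ell|-1)\Bigr)\Bigl(\sum_\ell\frac1{|\ell|(|\ell|-1)}\Bigr)\leq\frac{n(n-1)}q\sum_\ell\frac1{|\ell|}.
\]
Inserting this in Theorem \ref{master}, we obtain
\begin{equation}\label{almost}
\frac{n-q-1}{n(n-1)}\,W_2^2=\frac{W_2^2}n-\frac{q\,W_2^2}{n(n-1)}\ \geq\ \sum_{y\in L_3}\kappa(y).
\end{equation}
By Proposition \ref{kappabound}(ii) the right-hand side is at least $c_qW_3$, which proves the inequality. If equality holds, then $\kappa(y)=c_q$, and hence $|y|=q^2+q+1$, for every plane $y$.

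Conversely, suppose that all planes have $q^2+q+1$ points. Every line lies in a plane, so \eqref{vlower} shows that all lines have exactly $q+1$ points. By \eqref{pairs}, $W_2=n(n-1)/(q(q+1))$, and each plane contains $q^2+q+1$ lines. The planes through a given line partition the $n-q-1$ points outside it into sets of size $q^2$. Hence
\[
(q^2+q+1)\,W_3=\frac{n-q-1}{q^2}\,W_2 ,
\]
and the right-hand side of the inequality equals $n(n-1)W_2/(q(q+1))=W_2^2$.
\end{proof}

The hypothesis on the lines is always satisfied for $q=1$.

\begin{corollary}\label{plptrue}
Conjecture \ref{plp} is true, and equality holds if and only if every plane has exactly three points. More precisely, if $W_3^+$ is the number of planes with at least four points, then
\[
W_2^2\ \geq\ \frac{n-1}{n-2}\cdot W_1\Bigl(\frac32\,W_3+\frac13\,W_3^+\Bigr).
\]
\end{corollary}

\begin{proof}
The first statement is Theorem \ref{qplp} for $q=1$. The second follows from \eqref{almost} for $q=1$ and Proposition \ref{kappabound}(i).
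\end{proof}

\begin{example}
The lattice of subspaces of $\mathbb{F}_q^{\,r}$, $r\geq3$, attains equality in Theorem \ref{qplp}. For $q=2$ and $r=4$ we have $(W_1,W_2,W_3)=(15,35,15)$, and $35^2=\frac{14}3\cdot\frac{14}{12}\cdot15^2$. Boolean lattices of rank at least three, and their truncations of rank at least four, attain equality in Conjecture \ref{plp}.
\end{example}

\begin{corollary}\label{rankfour}
Mason's inequalities \eqref{mason} hold for all geometric lattices of rank at most four.
\end{corollary}

\begin{proof}
The case $k=1$ is the bound $W_2\leq\binom n2$, and the case $k=2$ is Corollary~\ref{plptrue}. Let $k=3$, so that $\rho(L)=4$ and $W_4=1$. If $n=4$, then $L$ is Boolean and \eqref{mason} is an equality. If $n\geq5$, then the constant in \eqref{mason} is at most $2$. Each line is the meet of two distinct planes, so $2W_2\leq2\binom{W_3}2<W_3^2$.
\end{proof}

\section{A question on flats of higher rank}\label{higher}
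By Corollary \ref{plptrue}, the inequality $W_k^2\geq W_{k-1}W_{k+1}$ holds in every geometric lattice for $k\leq2$. By \cite{Larson}, it fails for some $k$.

\begin{question}
What is the least $k$ for which some geometric lattice satisfies $W_k^2<W_{k-1}W_{k+1}$? In particular, is $W_3^2\geq W_2W_4$ always true?
\end{question}

Theorem \ref{resolve} is available for every $k$, so a positive answer for $k=3$ would follow from a balanced $3$-weighting in which each element of rank four contributes at least one. Our proof of Theorem \ref{local} does not provide such a weighting. Lemma \ref{fisher} depends on the fact that any two points lie on a line, whereas two lines need not lie in a plane.

\end{document}
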